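\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate,times}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ben}{\begin{enumerate}[{\bf (1)}]}
\newcommand{\een}{\end{enumerate}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cE{{\mathcal E}}\def\cH{{\mathcal H}}
\def\cJ{{\mathcal J}}\def\cO{{\mathcal O}}\def\cT{{\mathcal T}}
\def\fF{{\mathfrak F}}\def\fG{{\mathfrak G}}\def\fu{{\mathfrak u}}
\def\bH{{\mathbf H}}\def\bone{{\mathbf 1}}\def\sT{{\mathsf T}}
\def\rr{{\mathbb R}}\def\cc{{\mathbb C}}\def\zz{{\mathbb Z}}
\def\e{{\rm e}}\def\i{{\rm i}}\def\d{{\rm d}}\def\tr{{\rm tr}}\def\fr{{\rm fr}}
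\def\ch{{\rm ch}}\def\ad{{\rm ad}\,}\def\la{\langle}\def\ra{\rangle}
\renewcommand\Re{{\rm Re}\,}\renewcommand\Im{{\rm Im}\,}
\def\proof{\noindent{\bf Proof.}\ \ }
\def\qed{\hfill$\Box$\medskip}

\begin{document}
\title{Steady states and entropic fluctuation theorems for\\ fully interacting quantum spin reservoirs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.} For a non-empty open set of open quantum spin systems at high
temperature we prove ergodicity of the reservoirs, exponential relaxation to a unique
non-equilibrium steady state, strict positivity of entropy production, the Green--Kubo formula,
and the Evans--Searles and Gallavotti--Cohen fluctuation theorems. The examples include
Heisenberg reservoirs on trees and hyperbolic lattices of large degree, with a generic coupling
of arbitrary strength to the small system.}

\tableofcontents

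\section{Introduction}

An {\sl Open Quantum Spin System} (OQ2S) consists of finitely many spins coupled to several
infinite spin systems, each initially in thermal equilibrium. The model is due to
Ruelle~\cite{Ru01}. Benoist, Bruneau, Jak\v si\'c, Panati and Pillet~\cite{TDL} obtained its
two-time measurement entropy production (2TMEP) as a thermodynamic limit, at fixed time and
under the hypothesis~(SE) that the reservoirs are ergodic. They point out that (SE) has been
verified in very few cases, and that the complexity of interacting reservoirs is the main
obstacle to understanding OQ2S.

The motivation for~\cite{TDL} lies in the large time limit. The program
of~\cite{Note,EF2}, reviewed in~\cite{Review}, asks whether the system relaxes to a
non-equilibrium steady state (NESS), and whether entropy production obeys a large deviation
principle in the initial state (Evans--Searles) and in the NESS (Gallavotti--Cohen). Its
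strongest statement, the strong {\sl Principle of Regular Entropic Fluctuations} (PREF), is that
the transient and the steady entropic functionals have the same growth rate.

To our knowledge, results of this kind for Hamiltonian reservoirs have so far required ideal
gases or exactly solvable models. See~\cite{JP02,AP03,FMU03,JOP07} for NESS and linear response,
\cite{dR09,JOPP} for large deviations, and~\cite{SF} for the strong PREF in the weakly coupled
Spin--Fermion Model. Ruelle's construction of NESS~\cite{Ru00} allows for interacting
reservoirs, but it assumes asymptotic abelianness in time.

We carry out this program for a class of fully interacting reservoirs at high temperature.
No unverified dynamical hypothesis remains, and the results survive every sufficiently small
change of the interaction, made simultaneously at all sites. The class consists of reservoirs
with non-amenable geometry. Short range reservoirs on $\zz^d$ are not covered.

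The argument rests on one inequality at infinite temperature, $\i[L,A]\ge N$ up to a finite rank
error. Here $L$ is the Liouvillean, $A$ is a sum of local terms, and $N$ counts the sites on
which an observable acts non-trivially. The inequality plays the part of the Anosov property in
the classical theorem of Gallavotti and Cohen~\cite{GC95}. It is stable because all extensive
perturbations of $L$ are bounded by $N$. We show that a small change of the inverse
temperatures, which leads to a disjoint representation, can be rewritten as such a perturbation.

Several ideas are borrowed. Positive commutators and complex deformations go back
to~\cite{Mo81,AC71}, and their classical counterparts are the Lyapunov forms and escape
functions of~\cite{Le80,FS11}. The description of NESS and entropic functionals by resonances of
transfer operators is that of~\cite{JP02,EF2}. The operator $N$ is the operator size
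of~\cite{RSS18}. The expectation that $L$, $N$ and $\i[L,N]$ roughly generate
$\mathfrak{sl}_2$ comes from~\cite{PCASA,LMZ19}; see~\cite{AD20} for operator growth on trees
and~\cite{Pr02} for numerical evidence of many-body resonances. Quasi-local unitary preparation
of purified Gibbs states is discussed in~\cite{SM16}. A different quantum Anosov property, based
on exact commutation relations, was proposed in~\cite{ENTS}.

Section~\ref{sec-abstract} derives the non-equilibrium theory from the commutator inequality
(Theorem~\ref{thm-main}) and proves its stability (Proposition~\ref{prop-open}).
Section~\ref{sec-models} verifies the inequality for concrete systems
(Theorem~\ref{thm-models}) and ends with remarks on what remains open.

\section{An abstract spectral scheme}
\label{sec-abstract}

\subsection{The OQ2S setting}

We use the setting of~\cite[Section~3.2]{TDL}. The set of sites is
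$G=S\sqcup R_1\sqcup\dots\sqcup R_M$, with $S$ finite and each $R_j$ countably infinite. All
sites carry the same finite dimensional Hilbert space. We write $\cO_X$ for the observables in a
finite set $X$, $\cO$ for the quasi-local algebra, and $\tr$ for its tracial state. We fix
$\lambda>0$ and always assume the following of the interaction $\Phi$.

\begin{quote}{\bf (DEC)}
$\|\Phi\|_\lambda:=\sup_x\sum_{X\ni x}\e^{\lambda|X|}\|\Phi(X)\|<\infty$, and $\Phi(X)=0$ if $X$
meets two different reservoirs.
\end{quote}

Let $\Phi_j$ be the restriction of $\Phi$ to subsets of $R_j$, and $\tau_j^t=\e^{t\delta_j}$ its
dynamics. The restriction of $\Phi$ to sets meeting $S$ is the {\sl coupling}. Its sum is
$H_S+V$, where $H_S$ collects the terms inside $S$. The dynamics $\tau$ of $\Phi$ has generator
$\delta_\fr+\i[V,\cdot\,]$, with $\delta_\fr=\i[H_S,\cdot\,]+\sum_j\delta_j$. For inverse
temperatures $\beta=(\beta_1,\dots,\beta_M)$, the energy flux into $R_j$ and the entropy
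production observable are
\[
\cJ_j=-\delta_j(V),\qquad\sigma=\sum_j\beta_j\cJ_j.
\]
The system is time-reversal invariant (TRI) if all $\Phi(X)$ are real in some product basis.

In formulas referring to a finite volume $\Lambda$, $H$ is the total Hamiltonian,
$\bH=(H_1,\dots,H_M)$ is the family of reservoir Hamiltonians, and $\omega_\Lambda$ is the state
with density proportional to $\e^{-\beta\cdot\bH}$. For small $\beta$ the limit
$\omega=\lim_\Lambda\omega_\Lambda$ exists, see~\eqref{eq-state}. It is the product of the trace
on $\cO_S$ with $\omega_R=\otimes_j\omega_{\beta_j}$, where $\omega_{\beta_j}$ is a
$(\tau_j,\beta_j)$-KMS state~\cite[Section~6.2]{BR}. This is our reference state.

Two measurements of $\bH$, at times $0$ and $t$, give a random vector $\Delta E$ of energy
increments. Its Laplace transform in the thermodynamic limit is
\[
\fG_t(\xi)=\lim_\Lambda\omega_\Lambda\big(\e^{\i tH}\e^{-\xi\cdot\bH}\e^{-\i tH}\e^{\xi\cdot\bH}\big).
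\]
With $c_t(\alpha)=[D\omega_{-t}:D\omega]_\alpha$ the Connes cocycle, the three entropic
functionals of~\cite{EF2} in a state $\nu$ are
\begin{gather*}
\fF^{\rm 2tm}_{\nu,t}(\alpha)=(\nu|_{\cO_S}\otimes\omega_R)(c_t(\alpha)),\qquad
\fF^{\rm qpsc}_{\nu,t}(\alpha)=\nu(c_t(\alpha)),\\
\fF^{\rm anc}_{\nu,t}(\alpha)=\nu\big(c_t(\bar\alpha/2)^\ast c_t(\alpha/2)\big).
\end{gather*}
They refer to two-time measurement, phase space contraction and ancilla tomography. If the
reservoirs are ergodic, then $\fF^{\rm 2tm}_{\nu,t}(\alpha)=\int\e^{-\alpha s}\d Q_{\nu,t}(s)$
for $\alpha\in\i\rr$, where $Q_{\nu,t}$ is the law of the 2TMEP. This holds for $\omega$-normal
$\nu$ and defines $Q_{\nu,t}$ by continuity for all states~\cite[Theorems~1.5 and~1.6]{Note}.

\subsection{A general scheme}

Let $\cH$ be the completion of $\cO$ for the inner product $\tr(B^\ast B')$, and
$\Omega=1\in\cH$. Then $\cH$ is the infinite tensor product of the spaces $\cH_x=\cO_{\{x\}}$.
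Elements of the spaces $\cH_X=\cO_X$ are called local vectors. Let $\cB_X$ be the algebra of all
operators on $\cH_X$, viewed as acting on $\cH$. Let $p_X\in\cB_X$ be the projection onto the
vector $1\in\cH_X$, and set
\[
q_X=1-p_X,\qquad n_x=q_{\{x\}},\qquad N_X=\sum_{x\in X}n_x,\qquad N=N_G.
\]

A {\sl $\cB$-interaction} is a map $X\mapsto\Psi(X)\in\cB_X$, not necessarily self-adjoint. Its
norms $\|\Psi\|_\mu$ are defined as in~(DEC). It is {\sl centered} if
$\Psi(X)=q_X\Psi(X)q_X$ for all $X$. In that case we also write $\Psi$ for the operator
$\sum_X\Psi(X)$ on local vectors. Since $q_X\le N_X$,
\beq
|\la\psi,\Psi\psi\ra|\le\|\Psi\|_0\la\psi,N\psi\ra.
\label{eq-rel}
\eeq
Operator inequalities are meant as forms on local vectors, and $\Re Y=(Y+Y^\ast)/2$.

Denote left and right multiplication by $\ell$ and $r$. Then $L(X)=\ell(\Phi(X))-r(\Phi(X))$ is
centered, and the closure of $L$ satisfies $\e^{\i tL}B=\tau^t(B)$. We say that $\Phi$ is
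{\sl hyperbolic} if the following holds.

\begin{quote}{\bf (HYP)}
\ben
\item There are a centered self-adjoint $\cB$-interaction $A$ with $\|A\|_\lambda<\infty$ and a
finite rank operator $F\ge0$ with $F\Omega=0$, such that
\[\i[L,A]\ge N-F.\]
\item $L$ has no eigenvector orthogonal to $\Omega$.
\een
\end{quote}

We will see that Part~(2) is automatic if $F=0$, and that (HYP) makes the integrals in the next
assumption converge. We write $\bone=(1,\dots,1)\in\rr^M$.

\begin{quote}{\bf (CON)}
The matrix $\kappa^0_{jk}=\int_\rr\tr(\cJ_j\tau^t(\cJ_k))\d t$ is positive definite on
$\bone^\perp$.
\end{quote}

\begin{definition}
An OQ2S is hyperbolic if $\Phi,\Phi_1,\dots,\Phi_M$ are hyperbolic. It is conducting if it is
hyperbolic and satisfies~{\rm(CON)}.
\end{definition}

Neither property involves the temperatures. Below, $f_t\asymp\e^{tz}$ means that $\e^{-tz}f_t$
converges exponentially fast as $t\to\infty$, uniformly in the parameters, to a number at
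distance at most $\frac12$ from $1$.

\begin{theorem}\label{thm-main}
For a hyperbolic OQ2S there are $\rho,\gamma>0$ and a function $\chi(\xi,\beta)$, holomorphic for
$\xi,\beta\in\cc^M$ with $|\xi|,|\beta|<3\rho$, such that the following hold for all
$\beta\in\,]0,\infty[^M$ with $|\beta|<\rho$.
\ben
\item {\rm Ergodicity.} For local $B,B'$ in $R_j$,
\[
\omega_{\beta_j}(B\tau_j^t(B'))=\omega_{\beta_j}(B)\omega_{\beta_j}(B')+O(\e^{-\gamma|t|}).
\]
Every $\omega_{\beta_j}$-normal state converges to $\omega_{\beta_j}$ under $\tau_j$. In
particular, Assumption~{\rm(SE)} of~\cite{TDL} holds.

\item {\rm NESS.} There is a state $\omega_+$ such that
$\lim_{t\to\infty}\nu(\tau^t(B))=\omega_+(B)$ for all $\omega$-normal $\nu$ and all $B\in\cO$.
For local $B$, $\omega_+(B)$ is analytic in $\beta$ and
$\omega(\tau^t(B))=\omega_+(B)+O(\e^{-\gamma t})$.

\item {\rm Heat statistics.} $\fG_t(\xi)\asymp\e^{t\chi(\xi,\beta)}$ for $|\xi|<3\rho$. On its
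domain, $\chi$ satisfies $\chi(\xi+s\bone,\beta)=\chi(\xi,\beta)$ and, under TRI,
$\chi(\beta-\xi,\beta)=\chi(\xi,\beta)$.

\item {\rm Fluctuation theorems and PREF.} Set $e(\alpha)=\chi(\alpha\beta,\beta)$. For
$|\alpha|<3$ and $\nu\in\{\omega,\omega_+\}$, each of
$\fF^{\rm 2tm}_{\nu,t}(\alpha)$, $\fF^{\rm qpsc}_{\nu,t}(\alpha)$,
$\fF^{\rm anc}_{\nu,t}(\alpha)$ is $\asymp\e^{te(\alpha)}$. For every state $\nu$ and every
non-empty open interval $U\subset\,]-e'(2),-e'(-1)[$,
\[
\lim_{t\to\infty}\frac1t\log Q_{\nu,t}(tU)=-\inf_{s\in U}I(s),\qquad
I(s)=\sup_{-1\le\alpha\le2}(-\alpha s-e(\alpha)).
\]
Under TRI, $I(-s)=I(s)+s$.

\item {\rm Central limit theorem and linear response.} The vector
$(\Delta E-t\omega_+(\cJ))/\sqrt t$ converges in law to a centered Gaussian with covariance
\[
\kappa_{jk}=\int_\rr\big[\omega_+(\cJ_j\tau^t(\cJ_k))-\omega_+(\cJ_j)\omega_+(\cJ_k)\big]\d t.
\]
Under TRI and for $\beta\in\rr\bone$, the Green--Kubo and Onsager relations hold:
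\[
\partial_{\beta_k}\omega_+(\cJ_j)=\tfrac12\kappa_{jk}=\partial_{\beta_j}\omega_+(\cJ_k).
\]

\item {\rm Entropy production.} If the system is conducting, then there is $c>0$, independent of
$\beta$, such that
\[\omega_+(\sigma)\ge c\sum_{j,k}(\beta_j-\beta_k)^2.\]
\een
\end{theorem}

The proof gives $e(0)=e(1)=0$ and $e'(0)=-\omega_+(\sigma)$. So if $\omega_+(\sigma)>0$, the
analytic convex function $e$ is strictly convex, and the window in Part~(4) contains both $0$
and $\omega_+(\sigma)$.

\begin{proposition}\label{prop-open}
The hyperbolic OQ2S and the conducting OQ2S form open subsets of the Banach space of
interactions satisfying~{\rm(DEC)}.
\end{proposition}

Both results are proved in Section~\ref{sec-proof}, after two preparatory steps.

\subsection{Reduction to infinite temperature}
\label{sec-local}

For $\mu>0$ let $\cB_\mu$ be the Banach algebra of sums $B=\sum_XB(X)$, $B(X)\in\cB_X$, with norm
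$|B|_\mu=\inf\sum_X\e^{\mu|X|}\|B(X)\|$. The infimum is over all such decompositions. Define
$\cO_\mu$ in the same way. For $\cB$-interactions set
\[
[\Psi,B]=\sum_X[\Psi(X),B],\qquad
[\Psi_1,\Psi_2](X)=\sum_{X_1\cup X_2=X}[\Psi_1(X_1),\Psi_2(X_2)].
\]
Let $\|\Psi\|'_\mu$ be $\|\Psi\|_\mu$ with an additional factor $|X|$ in the sum. Only overlapping
sets contribute to commutators, so for $0<d<\mu$,
\beq
\begin{gathered}
|[\Psi,B]|_{\mu-d}\le d^{-1}\|\Psi\|_\mu|B|_\mu,\qquad
\|\Psi\|'_{\mu-d}\le(\e d)^{-1}\|\Psi\|_\mu,\\
\|[\Psi_1,\Psi_2]\|_\mu\le2\|\Psi_1\|'_\mu\|\Psi_2\|_\mu+2\|\Psi_1\|_\mu\|\Psi_2\|'_\mu.
\end{gathered}
\label{eq-comm}
\eeq
Divide the loss $d$ into $n$ equal parts. An $n$-fold commutator with interactions of $\mu$-norm
at most $a$ is then bounded by $n!(6a/d)^n$, as a map from index $\mu$ to index $\mu-d$. This
holds on $\cB_\mu$ and on interactions, and has two consequences.

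First, Dyson series of such commutators converge on the time interval $[0,1]$ if $a\le d/12$,
and differ from the identity by $O(a/d)$.

Second, let $\cE=\bigcup_{\mu>0}\cB_\mu\Omega$. If $\Psi$ is centered with $\|\Psi\|_\mu<\infty$,
then $\Psi B\Omega=[\Psi,B]\Omega$. Hence, for $W\in\cB_\mu$, the operator $\Psi+W$ preserves
$\cE$, and each $\psi\in\cE$ is an analytic vector:
\beq
\|(\Psi+W)^n\psi\|\le c^{n+1}n!.
\label{eq-an}
\eeq
Here $c$ depends only on $\psi$, $\mu$ and bounds for $\|\Psi\|_\mu$ and $|W|_\mu$. Vectors in
$\cE$ are limits of local vectors in the graph norms of $\Psi$ and $N$, so our form inequalities
extend to $\cE$.

In all these constructions, the term indexed by $X$ depends only on input terms indexed by
subsets of $X$. Summing over $X\subseteq\Lambda$ therefore gives exactly the corresponding
object of the finite system $\Lambda$. Thus {\sl algebraic identities can be checked in finite
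volume.}

From now on $d=\lambda/10$.

\begin{lemma}\label{lem-dress}
For small $\beta\in\cc^M$ there are $\cB$-interactions $\Xi_s$, $s\in[0,1]$, analytic in
$(s,\beta)$ and with $\|\Xi_s\|_{\lambda-d}=O(|\beta|)$, with the following property. For real
$\beta$ and every finite $\Lambda$, the solution of
$\partial_sU_s=U_s\sum_{X\subseteq\Lambda}\Xi_s(X)$, $U_0=1$, is unitary, and $U_1\Omega$ is a
multiple of $\e^{-\beta\cdot\bH/2}\in\cH_\Lambda$.
\end{lemma}

\proof For a $\cB$-interaction $Y$ put $Y^\flat(X)=\frac12[p_X,Y(X)]$, so that
$\|Y^\flat(X)\|\le\|Y(X)\|$. We solve
\[
\partial_sY_s=[Y_s,Y_s^\flat],\qquad Y_0=\sum_j\beta_j\ell(\Phi_j),
\]
by a series $Y_s=\sum_ns^nY^{(n)}$, with
$(n+1)Y^{(n+1)}=\sum_{k=0}^n[Y^{(k)},Y^{(n-k)\flat}]$. We claim that
$\|Y^{(n)}\|_{\lambda-h}\le c_nh^{-n}$ for $0<h<\lambda$, where $c_0=\|Y_0\|_\lambda$ and
$c_{n+1}=4\sum_kc_kc_{n-k}$.

Indeed, the claim for $k$ and~\eqref{eq-comm} with loss $h/(k+1)$ give
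$\|Y^{(k)}\|'_{\lambda-h}\le(k+1)c_kh^{-k-1}$. Therefore
\[
(n+1)\|Y^{(n+1)}\|_{\lambda-h}\le2(n+2)h^{-n-1}\sum_kc_kc_{n-k},
\]
which is the claim for $n+1$. The Catalan recursion yields $c_n\le16^nc_0^{n+1}$. For small
$\beta$ the series thus converges in $\|\cdot\|_{\lambda-d}$, and we set $\Xi_s=Y_s^\flat$.

For real $\beta$, $Y_s$ is self-adjoint and $\Xi_s$ is anti-self-adjoint. In finite volume
$Y_s=U_s^{-1}\ell(\beta\cdot\bH)U_s$, and by construction
$\Xi_s\Omega=-\frac12(Y_s-\la\Omega,Y_s\Omega\ra)\Omega$. Hence
\[
\partial_sU_s\Omega=-\tfrac12\big(\ell(\beta\cdot\bH)-\la\Omega,Y_s\Omega\ra\big)U_s\Omega,
\]
which proves the last assertion.\qed

Assume~(HYP)(1) and let $\theta>0$ be small. Let $\fu_\beta$ be the time-one map of
$\partial_sB_s=[B_s,\Xi_s]$, followed by $\e^{\theta\,\ad A}$. In finite volume
\[
\fu_\beta(B)=\e^{\theta A}U_1^{-1}BU_1\e^{-\theta A}.
\]
For $\lambda/2\le\mu\le\lambda-d$, $\fu_\beta$ is a homomorphism $\cB_\mu\to\cB_{\mu-2d}$. It acts
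on interactions with the same loss, and it is holomorphic in $\beta$. Put
\[
\cA=\bigcup_{\mu>\lambda/2}\cO_\mu,\qquad\iota=\fu_\beta\circ\ell.
\]
Since $A$ is centered, Lemma~\ref{lem-dress} gives, for real $\beta$,
\beq
\omega(B)=\la\Omega,\iota(B)\Omega\ra,\qquad B\in\cA.
\label{eq-state}
\eeq

Write $L=L_\fr+L_V$, where $L_V$ contains the terms coming from $V$.

\begin{lemma}\label{lem-centered}
The interaction $\fu_\beta(L_\fr)$ is centered.
\end{lemma}

\proof Let $\beta$ be real. In every finite $\Lambda\subset G$ the free Hamiltonian commutes with
$\bH$, so $L_\fr U_1\Omega=0$. Thus $\sum_{X\subseteq\Lambda}\fu_\beta(L_\fr)(X)$ and its adjoint
annihilate $\Omega$ for every $\Lambda$. Induction on $|\Lambda|$ shows that the same is true of
each term. The case of complex $\beta$ follows by analyticity.\qed

\subsection{The deformed Liouvillean}

We continue to assume~(HYP)(1). The centered interaction $\Psi_0=\fu_0(L)$ equals
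$L+\theta[A,L]+O(\theta^2)$ in $\|\cdot\|_{\lambda/2}$. By~\eqref{eq-rel},
\beq
\Re(\i\Psi_0)\le-\theta\,\i[L,A]+c\theta^2N.
\label{eq-diss0}
\eeq
We fix $\theta$ with $c\theta\le\frac14$. Every centered $\Psi$ with
$\|\Psi-\Psi_0\|_{\lambda/2}<\theta/4$ then satisfies
\beq
\Re(\i\Psi)\le-\tfrac\theta2N+\theta F.
\label{eq-diss}
\eeq

\begin{lemma}\label{lem-semi}
For such $\Psi$ and any $W\in\cB_{\lambda/2}$, the closure $Z$ of $\i(\Psi+W)|_\cE$ generates a
strongly continuous semigroup. For $\psi\in\cE$ the map $t\mapsto\e^{tZ}\psi$ is real analytic on
$[0,\infty[$. The operator $\e^{tZ}$ is holomorphic in $(\Psi,W)$, and is locally Lipschitz in
$(\Psi,W)$ in operator norm, uniformly for $t\in[0,1]$.
\end{lemma}

\proof With $a=\theta\|F\|+\|W\|$, the operator $Z'=\i(\Psi+W)-a$ is dissipative on $\cE$. By
Phillips' theorem~\cite{Ph59}, it has an extension that generates a contraction semigroup $S_t$.
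For $\psi\in\cE$ we have $\partial_t^nS_t\psi=S_tZ'^n\psi$. By~\eqref{eq-an}, $S_t\psi$ is real
analytic, with a radius of convergence independent of $t$.

Let $\varphi\perp(1-Z')\cE$. All derivatives of $\la\varphi,S_t\psi\ra$ at $0$ equal
$\la\varphi,\psi\ra$, so this bounded function is $\e^t\la\varphi,\psi\ra$. Hence $\varphi=0$,
and the closure of $Z'$ is a generator by the Lumer--Phillips theorem.

The vectors $Z^n\psi$ are holomorphic in $(\Psi,W)$. The vector $\e^{tZ}\psi$ is obtained from
them by finitely many Taylor re-expansions in $t$, each locally uniformly convergent in
$(\Psi,W)$. Together with $\|\e^{tZ}\|\le\e^{at}$ this proves holomorphy. The Lipschitz bound is
Cauchy's estimate.\qed

Let $Z_0$ be the generator for $(\Psi,W)=(\Psi_0,0)$. Its semigroup fixes $\Omega$ and preserves
$\Omega^\perp$. Let $\sT$ be the restriction of $\e^{Z_0}$ to $\Omega^\perp$.

\begin{lemma}\label{lem-gap}
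The spectrum of $\sT$ lies in the closed unit disc. Its part in $|z|>\e^{-\theta/2}$ consists of
isolated eigenvalues of finite algebraic multiplicity. The spectral radius of $\sT$ is less than
$1$ if and only if {\rm(HYP)(2)} holds, and this is the case if $F=0$.
\end{lemma}

\proof By~\eqref{eq-diss}, $\e^{Z_0-\theta F}$ has norm at most $\e^{-\theta/2}$ on
$\Omega^\perp$. By Duhamel's formula it differs from $\sT$ by a compact operator. This gives the
second assertion, and $\|\sT\|<1$ if $F=0$.

For $B_1,B_2\in\cB_\mu$ with $\mu>\lambda/2$, and $t\ge0$,
\beq
\la\Omega,B_1\e^{\i tL}B_2\Omega\ra=\la\Omega,\fu_0(B_1)\e^{tZ_0}\fu_0(B_2)\Omega\ra.
\label{eq-zero}
\eeq
Indeed, both sides are real analytic in $t$. Their derivatives at $0$ agree because $\fu_0$
respects products, commutators, and expectations in $\Omega$. If $\sT$ has spectral radius less
than $1$, then~\eqref{eq-zero} gives $\e^{\i tL}\to|\Omega\ra\la\Omega|$ weakly, and (HYP)(2)
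follows.

Next apply~\eqref{eq-zero} to the images of local operators under $\e^{-\theta\,\ad A}$. For any
local $\varphi,\psi\perp\Omega$ we obtain $\varphi',\psi'\perp\Omega$ with
$\la\varphi,\sT^n\psi\ra=\la\varphi',\e^{\i nL}\psi'\ra$ for all $n\ge0$. Thus
\[
\la\varphi,(z-\sT)^{-1}\psi\ra=\la\varphi',(z-\e^{\i L})^{-1}\psi'\ra
\]
for large $|z|$. The right-hand side is analytic in $|z|>1$. Under~(HYP)(2) it is
$o(|z-z_0|^{-1})$ as $z$ tends radially to any $z_0$ on the unit circle, by the spectral theorem.
Local vectors are dense, so the resolvent of $\sT$ has no pole in $|z|>1$, and under (HYP)(2)
none on the circle.\qed

Now assume both parts of~(HYP). Choose $\gamma>0$ such that $\sT$ has spectral radius less than
$\e^{-2\gamma}$, and let $(\Psi,W)$ be close to $(\Psi_0,0)$. By Lemma~\ref{lem-semi} and
analytic perturbation theory~\cite{Kato}, $\e^Z$ has a simple eigenvalue near $1$, and the rest
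of its spectrum lies in $|z|<\e^{-2\gamma}$. The corresponding rank one Riesz projection $P$
commutes with the semigroup. Hence, uniformly in $(\Psi,W)$,
\beq
\e^{tZ}=\e^{tz_\ast}P+O(\e^{-2\gamma t}),\qquad t\ge0.
\label{eq-exp}
\eeq
Here $z_\ast$ and $P$ are holomorphic in $(\Psi,W)$ and equal $0$ and $|\Omega\ra\la\Omega|$ at
$(\Psi_0,0)$. We may assume $|z_\ast|\le\gamma$.

\subsection{Transfer operators and the large time limit}
\label{sec-proof}

\noindent{\bf Proof of Proposition~\ref{prop-open}.} Let $\Phi$ be hyperbolic and $\widetilde\Phi$
close to it. By~\eqref{eq-rel} and~\eqref{eq-comm}, (HYP)(1) holds for $\widetilde\Phi$ with $2A$
and $2F$. Keeping the same map $\fu_0$, the interaction $\fu_0(\widetilde L)$ is close to
$\Psi_0$. So $\widetilde\sT$ is close to $\sT$ in norm and has spectral radius less than $1$,
which gives (HYP)(2). The same applies to each $\Phi_j$.

Finally $\tr(\cJ_j)=0$, so~\eqref{eq-zero} gives, with $\iota$ taken at $\beta=0$,
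\beq
\kappa^0_{jk}=m_{jk}+m_{kj},\qquad
m_{jk}=\int_0^1\la\Omega,\iota(\cJ_j)(1-\sT)^{-1}\e^{tZ_0}\iota(\cJ_k)\Omega\ra\d t.
\label{eq-kappa}
\eeq
This is continuous in $\Phi$, so (CON) is an open condition.\qed

For small $\xi\in\cc^M$, the elements $V_\xi=\lim_\Lambda\e^{\xi\cdot\bH}V\e^{-\xi\cdot\bH}$ form a
holomorphic family in $\cO_{\lambda-d}$. Let $\cT^t_{\xi,\eta}$ be the group on $\cO$ generated by
the bounded perturbation
\[
{\mathfrak g}B=\delta_\fr(B)+\i V_\xi B-\i BV_{-\eta}
\]
of $\delta_\fr$. By the Dyson expansion it is the strong limit of its finite volume version
\beq
\cT^t_{\xi,\eta}(B)=\e^{\xi\cdot\bH}\e^{\i tH}\e^{-\xi\cdot\bH}\,B\,
\e^{-\eta\cdot\bH}\e^{-\i tH}\e^{\eta\cdot\bH}.
\label{eq-T}
\eeq
In particular $\cT_{0,0}^t=\tau^t$ and $\omega(\cT^t_{\xi,\eta}(1))=\fG_t(\xi+\eta)$.

For $\alpha\in\i\rr$ one has $c_t(\alpha)=\Gamma_t\varsigma_\omega^{-\i\alpha}(\Gamma_t^\ast)$,
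where $\Gamma_t$ is the interaction picture propagator and $\varsigma_\omega$ the modular group;
see the proof of~\cite[Lemma~2.4]{TDL}. This is also the norm limit of its finite volume version.
Comparison with~\eqref{eq-T} gives
\beq
c_t(\alpha)=\cT^t_{0,\alpha\beta}(1),\qquad
c_t(\bar\alpha/2)^\ast c_t(\alpha/2)=\cT^t_{\alpha\beta/2,\alpha\beta/2}(1).
\label{eq-cocycle}
\eeq
These formulas provide the analytic continuation to all $\alpha$ with $|\alpha\beta|$ small.

Let $Z_{\xi,\eta}$ be the generator of Lemma~\ref{lem-semi} for
\[
\Psi=\fu_\beta(L_\fr)+\fu_0(L_V),\qquad
W=\fu_\beta\big(\ell(V_\xi)-r(V_{\beta/2-\eta})\big)-\fu_0\big(\ell(V)-r(V)\big).
\]
By Lemma~\ref{lem-centered}, $\Psi$ is centered. The pair $(\Psi,W)$ is holomorphic in
$(\xi,\eta,\beta)$ and equals $(\Psi_0,0)$ at the origin. So~\eqref{eq-exp} applies near the
origin. We write $z_{\xi,\eta}$ and $P_{\xi,\eta}$ for $z_\ast$ and $P$, suppressing $\beta$.

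\begin{lemma}\label{lem-master}
For small real $\beta$, small $\xi,\eta\in\cc^M$, $B_1,B_2\in\cA$ and $s,t\ge0$,
\beq
\omega\big(\tau^s(B_1\cT^t_{\xi,\eta}(B_2))\big)
=\la\Omega,\e^{sZ_{0,0}}\iota(B_1)\e^{tZ_{\xi,\eta}}\iota(B_2)\Omega\ra.
\label{eq-master}
\eeq
\end{lemma}

\proof In finite volume,
\[
({\mathfrak g}B)\e^{-\beta\cdot\bH/2}
=\i\big(L_\fr+\ell(V_\xi)-r(V_{\beta/2-\eta})\big)\big(B\e^{-\beta\cdot\bH/2}\big).
\]
Apply $\e^{\theta A}U_1^{-1}$ and pass to the limit. This gives
$\iota({\mathfrak g}B)\Omega=Z_{\xi,\eta}\iota(B)\Omega$ for $B\in\cA$. By~\eqref{eq-comm}, $\cA$
is invariant under $\mathfrak g$ and consists of analytic vectors for it.

For $t=0$, both sides of~\eqref{eq-master} are real analytic in $s$, and their derivatives at
$s=0$ agree by~\eqref{eq-state}. For fixed $s$, both sides are real analytic in $t$. Their
derivatives at $t=0$ agree by the case just proved, applied to $B_1{\mathfrak g}^nB_2$.\qed

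\noindent{\bf Proof of Theorem~\ref{thm-main}.} We decrease $\rho$ and $\gamma$ when needed. The
identities below hold for all small real $\beta$, including $\beta=0$.

\medskip\noindent{\bf (2)} Since $Z_{0,0}\Omega=0$, we have $z_{0,0}=0$, and $P_{0,0}$ has range
$\cc\Omega$. Set $\omega_+(B)=\la\Omega,P_{0,0}\iota(B)\Omega\ra$ for $B\in\cA$. This is analytic
in $\beta$. By~\eqref{eq-exp} and~\eqref{eq-master},
\beq
\omega(B_1\tau^t(B_2))=\omega(B_1)\omega_+(B_2)+O(\e^{-2\gamma t}).
\label{eq-mix}
\eeq
As a limit of states, $\omega_+$ extends to a state on $\cO$. For local $Y$ the KMS condition
gives $\omega(Y^\ast BY)=\omega(Y_\beta Y^\ast B)$, where $Y_\beta\in\cA$ is defined like
$V_\beta$. Thus $\omega(Y^\ast\tau^t(B)Y)\to\omega(Y^\ast Y)\omega_+(B)$. Finite sums of the
functionals $\omega(Y^\ast\cdot Y)$ are norm dense among normal positive functionals, and (2)
follows.

\medskip\noindent{\bf (1)} Apply the preceding argument to $\Phi_j$ alone, with $S=\emptyset$ and
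$V=0$. The reference state is then invariant, so it equals $\omega_+$.

\medskip\noindent{\bf (3)} Set $\chi(\xi,\beta)=z_{0,\xi}$. By~\eqref{eq-exp}
and~\eqref{eq-master}, $\fG_t(\xi+\eta)\asymp\e^{tz_{\xi,\eta}}$. This proves the first claim and
shows that $z_{\xi,\eta}=\chi(\xi+\eta,\beta)$.

For small real $s$, solve $\partial_sX_s=X_s(H_S+V_{s\bone})$, $X_0=1$, in the Banach algebra
$\cO_{\lambda-d}$. In finite volume $X_s=\e^{sH}\e^{-s\bone\cdot\bH}$, so~\eqref{eq-T} gives
\[
\fG_t(\xi+s\bone)=\omega\big(X_s^{-1}\cT^t_{0,\xi}(X_s)\big)\asymp\e^{t\chi(\xi,\beta)}.
\]
This proves the translation symmetry, which was proposed in~\cite{AGMT}.

In finite volume $\fG_t(\xi)$ is a constant multiple of
$\tr(\e^{-(\beta-\xi)\cdot\bH}\e^{\i tH}\e^{-\xi\cdot\bH}\e^{-\i tH})$. For real $\xi$ this number
is real, so under TRI complex conjugation shows that it is invariant under
$\xi\mapsto\beta-\xi$. With or without TRI, $\fG_t(0)=\fG_t(\beta)=1$, and so
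\beq
\chi(0,\beta)=\chi(\beta,\beta)=0.
\label{eq-norm}
\eeq

\medskip\noindent{\bf (4)} For $\nu=\omega$ all three functionals equal $\fG_t(\alpha\beta)$
by~\eqref{eq-cocycle}. Letting $s\to\infty$ in~\eqref{eq-master} gives
\[
\omega_+(\cT^t_{\xi,\eta}(1))
=\e^{t\chi(\xi+\eta,\beta)}\la\Omega,P_{0,0}P_{\xi,\eta}\Omega\ra+O(\e^{-2\gamma t}),
\]
with a prefactor close to $1$. This settles $\fF^{\rm qpsc}_{\omega_+,t}$ and
$\fF^{\rm anc}_{\omega_+,t}$.

For any state $\nu$, $\fF^{\rm 2tm}_{\nu,t}(\alpha)=\omega(\varrho\,c_t(\alpha))$, where
$\varrho\in\cO_S$ is the density of $\nu|_{\cO_S}$. The prefactor is now
$\la\Omega,\iota(\varrho)P_{0,\alpha\beta}\Omega\ra$. It is close to $\omega(\varrho)=1$, uniformly
in $\nu$, because $\cO_S$ is finite dimensional. The characteristic function of $Q_{\nu,t}$ is
analytic in the disc $|\alpha|<3$, so its continuation is the Laplace transform of $Q_{\nu,t}$ on
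$]-3,3[$. The large deviation statement is then the local G\"artner--Ellis
theorem~\cite[Appendix~A]{JOPP}. The symmetry of $I$ follows from $e(1-\alpha)=e(\alpha)$.

\medskip\noindent{\bf (5)} For large $t$, the function $\log\fG_t(\xi)-t\chi(\xi,\beta)$ is
holomorphic, uniformly bounded, and zero at $\xi=0$. Replacing $\xi$ by $\i\xi/\sqrt t$ yields the
central limit theorem, with drift $-\nabla_\xi\chi(0,\beta)$ and covariance
$\nabla_\xi^2\chi(0,\beta)$. By Cauchy's estimates these are the limits of the mean and the
covariance of $\Delta E$, divided by $t$.

Put $\Delta_j=\int_0^t\tau^s(\cJ_j)\d s$. In finite volume $\Delta_j=\tau^t(H_j)-H_j$ and
$\omega_\Lambda$ commutes with $\bH$. Differentiating $\fG_t$ shows that the first two moments of
$\Delta E$ are $\omega(\Delta_j)$ and $\omega(\Delta_j\Delta_k)$. Hence
\beq
\omega_+(\cJ_j)=-\partial_{\xi_j}\chi(0,\beta).
\label{eq-flux}
\eeq
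Let $\hat\cJ_j=\cJ_j-\omega_+(\cJ_j)$. Then $P_{0,0}\iota(\hat\cJ_j)\Omega=0$,
and~\eqref{eq-master} gives, for $s,u\ge0$,
\[
\omega\big(\tau^s(\hat\cJ_j\tau^u(\hat\cJ_k))\big)
=\omega_+(\hat\cJ_j\tau^u(\hat\cJ_k))+O(\e^{-2\gamma(s+u)}).
\]
The first term on the right is $O(\e^{-2\gamma u})$, and the opposite time ordering follows by
complex conjugation. Integration gives $\nabla^2_\xi\chi(0,\beta)=\kappa$.

Linear response now follows by Gallavotti's argument~\cite{Ga96}. The two symmetries give
$\chi(\xi,b\bone+\zeta)=\chi(\zeta-\xi,b\bone+\zeta)$. Apply
$\partial_{\xi_j}\partial_{\zeta_k}$ at $\xi=\zeta=0$ and use~\eqref{eq-flux}.

\medskip\noindent{\bf (6)} Let $J(\beta)=\omega_+(\cJ)\in\rr^M$. By the translation symmetry,
$\bone\cdot J=0$.

Let $\beta=b\bone$ and $X=X_{-b/2}$. The normal state $\omega(X^\ast\cdot X)/\omega(X^\ast X)$ is
the limit of the finite volume Gibbs states of $H$. It is therefore $\tau$-invariant, and equals
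$\omega_+$ by~(2). In finite volume $\cJ_j=\i[H,H_j]$, so $J(b\bone)=0$.

Expanding~\eqref{eq-norm} to second order at $\beta=0$ gives
$\zeta\cdot J'(0)\zeta=\frac12\zeta\cdot\kappa^0\zeta$ for all $\zeta$. Write
$\beta=b\bone+\zeta$ with $\zeta\perp\bone$. Then
\[
\omega_+(\sigma)=\zeta\cdot\big(J(\beta)-J(b\bone)\big)
=\tfrac12\zeta\cdot\kappa^0\zeta+O(|\beta||\zeta|^2),
\]
and (CON) completes the proof.\qed

\section{Reservoirs with Heisenberg bonds}
\label{sec-models}

\subsection{The setting}

In this section all spins are $\frac12$, with Pauli matrices $\sigma_x^a$, $a=1,2,3$. Given an
integer $D$ and $\epsilon>0$, we assume:

\begin{quote}{\bf (RES)}
\ben
\item Each $R_j$ is the vertex set of a disjoint union of rooted trees in which every vertex $x$
has a set $\ch(x)$ of exactly $D$ children. We fix one root $r_j\in R_j$.
\item $\Phi_j$ is the sum of the Heisenberg bonds $\frac12\sum_a\sigma_x^a\sigma_y^a$,
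$y\in\ch(x)$, and of an interaction $\Phi'_j$. Each site belongs to finitely many $X$ with
$\Phi_j'(X)\ne0$, $\|\Phi'_j\|_\lambda<\infty$, and
\[
\sup_x\sum_{X\ni x}|X|\,\|\Phi_j'(X)\|\le\epsilon\sqrt D.
\]
\een
\end{quote}

The interaction $\Phi_j'$ need not be homogeneous or respect the trees. Here are three examples.

(a) The Heisenberg model on a rooted $D$-ary tree, with arbitrary magnetic fields of size at most
$\epsilon\sqrt D$.

(b) The nearest neighbor Heisenberg model on the triangulation of the hyperbolic plane with
vertex degree $D+5$, for $\epsilon\sqrt D\ge15$. The spheres around a fixed vertex are cycles.
Each vertex has at least $D+1$ consecutive neighbors on the next sphere, and shares only the
first and the last of them with other vertices of its own sphere. Discard the first and keep $D$
of the others as children. At most five bonds at each vertex remain, and they form $\Phi_j'$.

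(c) Any bounded finite range system, say on a half-space of $\zz^d$, to which Heisenberg bonds of
strength ${\rm const}\cdot D^{-1/2}$ are added along a spanning $D$-ary tree. This reduces
to~(RES) by a change of time unit. The added bonds are individually weak but have unbounded
range.

For explicit couplings we take a self-adjoint $H_S\in\cO_S$ and
\beq
V=\sum_jV_j,\qquad V_j=\sum_aQ_j^a\otimes\sigma^a_{r_j},\qquad Q_j^a=Q_j^{a\ast}\in\cO_S.
\label{eq-V}
\eeq

\begin{quote}{\bf (IRR)}
\ben
\item Only scalars in $\cO_S$ commute with $H_S$ and all $Q_j^a$.
\item If $[H_S+V,\sum_j\zeta_jV_j+B]=0$ with $\zeta\in\rr^M$ and $B\in\cO_S$, then
$\zeta\in\rr\bone$.
\een
\end{quote}

Part~(1) is the condition familiar from weak coupling theory~\cite{SL78}. Both parts are
necessary for the system to be conducting. If (1) fails, there is a non-trivial conserved
observable. If (2) fails, then $\zeta\cdot\cJ$ is a time derivative for some $\zeta\notin\rr\bone$.

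Both parts hold if $H_S$ is not a scalar and, for each $j$, the operators
$H_S,Q_j^1,Q_j^2,Q_j^3$ generate $\cO_S$. To see this, take the components of the equation in~(2)
that involve no root, and only the root $r_j$. They give $[H_S,B]=0$ and
$[Q_j^a,B-\zeta_jH_S]=0$. Hence $B-\zeta_jH_S$ is a scalar for every $j$, and the $\zeta_j$ are
equal.

\begin{theorem}\label{thm-models}
There are absolute constants $D_0$ and $\epsilon>0$ such that the following hold
under~{\rm(RES)}, for $D\ge D_0$, any $M$, and any finite $S\ne\emptyset$.
\ben
\item Each $\Phi_j$ is hyperbolic.
\item If $H_S$ and~\eqref{eq-V} satisfy~{\rm(IRR)}, then the OQ2S with coupling $g(H_S+V)$ is
conducting for all $g\in\rr$ outside a locally finite set.
\item The couplings for which the OQ2S is conducting form an open dense subset of the Banach
space of all couplings allowed by~{\rm(DEC)}. The same is true within the space of real couplings.
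\een
In particular, Theorem~\ref{thm-main} applies to these systems, and to all OQ2S sufficiently close
to one of them in $\|\cdot\|_\lambda$.
\end{theorem}

The proof consists of three lemmata. They treat the reservoirs, weak coupling, and the
continuation to arbitrary coupling.

\subsection{The commutator estimate}

Use the orthonormal basis $|0\ra=1$, $|a\ra=\sigma^a$ of $\cH_x$, and call $x$ occupied if
$n_x=1$. With summation over repeated spin indices, set
\[
f_x^a=|0\ra\la a|,\qquad K_x^a=f_x^a+f_x^{a\ast},\qquad
T_x^a=\i\varepsilon_{abc}|c\ra\la b|.
\]
Then $\ell(\sigma^a)=K^a+T^a$ and $r(\sigma^a)=K^a-T^a$. The $T_x^a$ are spin one operators on the
range of $n_x$, with $T_x^aT_x^a=2n_x$. Moreover $[T^a,Y^b]=\i\varepsilon_{abc}Y^c$ for
$Y=T,f,f^\ast,K$. Put
\[
k_x=\sum_{y\in\ch(x)}n_y,\qquad B_x^a=\sum_{y\in\ch(x)}f_y^a,\qquad m_x^a=\sum_{y\in\ch(x)}T_y^a.
\]
The Liouvillean of a Heisenberg bond is $T_x^aK_y^a+K_x^aT_y^a$. Hence that of
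$R=\bigcup_jR_j$ is
\[
L_R=\sum_{x\in R}(C_x+C_x^\ast+E_x)+L',\qquad C_x=T_x^aB_x^{a\ast},\qquad E_x=K_x^am_x^a,
\]
where $L'$ comes from the $\Phi_j'$. The operator $C_x$ lets an occupied site occupy one of its
children. The Cauchy--Schwarz inequality and the addition of angular momenta give
\beq
B_x^{a\ast}B_x^a\le k_x(D-k_x+1)\le Dk_x,\qquad m_x^am_x^a\le k_x(k_x+1).
\label{eq-B}
\eeq
The bound by $Dk_x$ also holds if the sum defining $B_x$ is restricted to a subset of $\ch(x)$.

Call two sites of $R$ adjacent if they are joined by a Heisenberg bond or lie in a common $X$ with
$\Phi_j'(X)\ne0$.

\begin{lemma}\label{lem-mourre}
There are absolute constants $D_0,\epsilon$ with the following property. Let $D\ge D_0$, and let
$0<w_x\le1$ satisfy $w_x\le\e^\epsilon w_y$ for adjacent $x,y\in R$. Then
\[
A_w=\i\sum_{x\in R}w_x(C_x^\ast-C_x)\quad\text{satisfies}\quad
\i[L_R,A_w]\ge\frac D5N_w,\quad\text{where } N_w=\sum_{x\in R}w_xn_x.
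\]
\end{lemma}

\proof We have $\i[L_R,A_w]=2\sum_xw_x\Re[L_R,C_x]$. In this proof $c$ denotes absolute constants.
We call a term attached to $x$ {\sl negligible} if its form is bounded by
$c\sqrt D\,(n_x+k_x+\sum_{y\in\ch(x)}k_y)$. After weighting and summation, such terms contribute
at most $c\sqrt DN_w$. Let $l_x=n_x1_{\{k_x=0\}}$, the indicator that $x$ is occupied and its
children are not.

\medskip\noindent{\sl Step 1: the term $[C_x^\ast,C_x]$.} Dropping the index $x$,
\[
[C^\ast,C]=T^aT^b[B^a,B^{b\ast}]+[T^a,T^b]B^{b\ast}B^a.
\]
Since $[B^a,B^{b\ast}]=\delta_{ab}(D-k)-\sum_{y\in\ch(x)}|b\ra\la a|_y$, the first term is $2Dn_x$
up to a negligible one. The second term preserves $n_x$ and $k$, and vanishes unless $n_x=1$ and
$k\ge1$.

The states of $\ch(x)$ with $k$ occupied sites embed isometrically in the space of $k$ bosons with
one-particle space $\cc^3\otimes\cc^D$. Under this embedding $B^a$ is the restriction of $\sqrt D$
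times the annihilation operator of $|a\ra\otimes D^{-1/2}(1,\dots,1)$. The second term is
therefore a compression of $D\,T^a\Sigma^a$, where $\Sigma$ is the total spin of the bosons in the
uniform mode. This spin is at most $k$, so the second term is at least $-D(k+1)$.

For $k=1$ we need a better bound. The block matrix $([T^a,T^b])_{b,a}$ is the scalar product of
two spin one operators, so the form of the second term is at least $-2\sum_a\|B^a\psi\|^2$. The
set $Y=\{y\in\ch(x):k_y\ge1\}$ is preserved by this term, and we may fix it. Split $B^a$ into the
sums over $\ch(x)\setminus Y$ and over $Y$. With $l=\sum_{y\in\ch(x)}l_y$ we get, for $k=1$,
\[
\sum_a\|B^a\psi\|^2\le\big(\sqrt D\|l\psi\|+\sqrt{|Y|}\|\psi\|\big)^2
\le D\la\psi,l\psi\ra+3\sqrt D\,|Y|\,\|\psi\|^2.
\]
The last term is negligible. Up to negligible terms, we conclude that
\beq
[C_x^\ast,C_x]\ge Dn_x\Big(2-(k_x+1)1_{\{k_x\ge2\}}-2\cdot1_{\{k_x=1\}}\sum_{y\in\ch(x)}l_y\Big).
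\label{eq-s1}
\eeq

\medskip\noindent{\sl Step 2: the term $[E_x,C_x]$.} We have
\[
[E,C]=\i\varepsilon_{abc}K^cB^{b\ast}m^a+\i\varepsilon_{abc}K^aT^bB^{c\ast}.
\]
The second term is negligible by~\eqref{eq-B}. Let $\psi_{n,k}$ be the component of $\psi$ with
$n_x=n$ and $k_x=k$. The first term maps the sector $(n,k)$ to $(1-n,k+1)$. For both values of
$n$,
\[
\sum_b\|\varepsilon_{abc}K^cm^a\psi_{n,k}\|^2\le2\sum_a\|m^a\psi_{n,k}\|^2.
\]
By~\eqref{eq-B}, the form of the first term is thus bounded by
\[
\sum_kh_k\big(\|\psi_{1,k+1}\|\|\psi_{0,k}\|+\|\psi_{1,k}\|\|\psi_{0,k+1}\|\big),\qquad
h_k=\sqrt2\,(k+1)\sqrt{k(D-k)}.
\]
Note that $h_0=0$. Since $\sqrt{k(D-k)}\le\min(D/2,\sqrt{kD})$, we have
$h_k+h_{k-1}\le\sqrt2D(k-1)+c\sqrt Dk$ for $k\ge1$. Now use $uv\le\frac14u^2+v^2$, with $u$ the
norm of the component in which $x$ is occupied. Up to negligible terms,
\beq
\Re[E_x,C_x]\ge-\sqrt2D(k_x-1)_+\big(1-\tfrac34n_x\big).
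\label{eq-s2}
\eeq

\medskip\noindent{\sl Step 3: summation.} Let $Dg_x$ be the sum of the right-hand sides
of~\eqref{eq-s1} and~\eqref{eq-s2}. It is a function of the occupation numbers. We let each site
pass the amount $t_x=\frac32n_x+\frac14l_x$ to its parent, and set
\[
g_x'=g_x-t_x+\sum_{y\in\ch(x)}t_y.
\]
Writing $k=k_x$, there are four cases:
\[
\begin{array}{ll}
n_x=0:&g_x'\ge\frac32k-\sqrt2(k-1)_+\ge0,\\[3pt]
n_x=1,\ k=0:&g_x'=\frac14,\\[3pt]
n_x=1,\ k=1:&g_x'=\frac14\text{ if the occupied child has }l_y=1,\text{ and }g_x'=2\text{ otherwise},\\[3pt]
n_x=1,\ k\ge2:&g_x'\ge(k-1)\big(\frac12-\frac{\sqrt2}4\big)>\frac18.
\end{array}
\]
So $g_x'\ge n_x/8$. Each site has at most one parent, and the weights vary slowly. Therefore
$\sum_xw_xg_x\ge(\frac18-c\epsilon)N_w$.

\medskip\noindent{\sl Step 4: the remaining Heisenberg terms.} They involve pairs $y\in\ch(x)$. We
have
\begin{gather*}
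[C_y^\ast,C_x]=[C_x^\ast,C_y]^\ast=\i\varepsilon_{abc}B_y^aT_x^bf_y^{c\ast},\qquad
[E_y,C_x]=[K_y^a,f_y^{b\ast}]m_y^aT_x^b,\\
[E_x,C_y]=\i\varepsilon_{abc}K_x^aB_y^{b\ast}T_y^c.
\end{gather*}
By~\eqref{eq-B}, each of these forms is bounded by $c\sqrt D(n_y+k_y)$, and is negligible.

The terms with two creation operators add up to
\[
\sum_x\sum_{y\in\ch(x)}(w_x-w_y)[C_y,C_x],\qquad
[C_y,C_x]=\i\varepsilon_{abc}B_y^{a\ast}T_x^bf_y^{c\ast}.
\]
The form of $[C_y,C_x]$ is bounded by $c(Dk_y+n_x)$, and $|w_x-w_y|\le c\epsilon w_x$. So this sum
is bounded by $c\epsilon DN_w$.

\medskip\noindent{\sl Step 5: the terms from $L'$.} Fix $X$ and consider
$[L'(X),T_x^af_y^{a\ast}]$ for $y\in\ch(x)$. If $y\in X$, its form is at most
\[
c\|L'(X)\|\,\|q_X\psi\|\big(\|q_X\psi\|+\|n_x\psi\|\big)
\le c\|L'(X)\|\la\psi,(\sqrt DN_X+D^{-1/2}n_x)\psi\ra.
\]
If $x\in X$, the sum over $y\in\ch(x)\setminus X$ has form bounded by
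$c\|L'(X)\|\sqrt D(N_X+k_x)$, by~\eqref{eq-B}. All other pairs contribute zero. Sum with weights
over $X$ and over $y\in X$, respectively $x\in X$. Each site is the parent of $D$ sites, so by
(RES)(2) the total is at most $c\epsilon DN_w$.

Altogether $\i[L_R,A_w]\ge(D/4-c\sqrt D-c\epsilon D)N_w$, and the lemma follows.\qed

From now on we also take $D_0\ge10$ and $\epsilon\le\frac1{20}$. With $w\equiv1$, the lemma
applied to a single reservoir gives (HYP)(1) with $F=0$. By Lemma~\ref{lem-gap}, this proves
Theorem~\ref{thm-models}(1).

\subsection{Coupling to the small system}

\begin{lemma}\label{lem-weak}
Under~{\rm(IRR)}, the OQ2S with coupling $g(H_S+V)$ is conducting for all small $g>0$.
\end{lemma}

\proof Constants $c$ may now depend on everything except $g$. Let
$\widehat S=S\cup\{r_1,\dots,r_M\}$ and $N_0=\sum_jn_{r_j}$, and let $\pi$ be the projection onto
$\ker N_0$. We have $L=L_R+gL_{\rm c}$, with $L_{\rm c}=[H_S+V,\cdot\,]\in\cB_{\widehat S}$. Write
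$L_{\rm c}=L_-+L_0+L_+$ according to the change of $N_0$. For $B\in\cH_S$,
\[
L_0B=[H_S,B],\qquad L_+B=\sum_j[Q_j^a,B]\otimes\sigma_{r_j}^a.
\]

\noindent{\sl Step 1: a conjugate operator for $S$.} Let $Y=L_-L_+$ on $\cH_S$, and let $Y^\natural$
be its block diagonal part with respect to the eigenspaces of $L_0$. There is a centered
self-adjoint $A_S\in\cB_S$ such that $Y+\i[L_0,A_S]=Y^\natural$ on $\cH_S$.

We claim that $Y^\natural>0$ on $\cH_S\ominus\cc\Omega$. Suppose that $[H_S,B]=EB$ and $L_+B=0$,
with $B\ne0$. By (IRR)(1), $B^\ast B$ is a scalar, so $B$ is invertible. The trace of
$B^{-1}H_SB=H_S+E$ gives $E=0$. Hence $B$ is a scalar, and the claim follows.

\medskip\noindent{\sl Step 2: hyperbolicity.} Let $A_1$ be $A_w$ for $w\equiv1$, and set
\[
A=A_1+gA_{\rm c},\qquad A_{\rm c}=\i(L_--L_+)+A_S.
\]
The term of order $g^0$ in $\i[L,A]$ is at least $\frac D5N_R$. The coefficient of $g$ is
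\[
\sum_j\Big(2\Re\big([L_0+2L_-,T^a_{r_j}]B^{a\ast}_{r_j}\big)+\i[K^a_{r_j},A_{\rm c}]m^a_{r_j}\Big)
+2\Re[L',L_+].
\]
Since $[L_0+2L_-,T^a_{r_j}]\pi=0$, the sum over $j$ is bounded by $cN_R$. In the last term only sets
$X$ containing some $r_j$ contribute. The components of $L_+\pi\psi$ belonging to different roots
are orthogonal, so (RES)(2) gives
\begin{align*}
2g|\la\psi,[L',L_+]\psi\ra|&\le4g\epsilon\sqrt D\,\|N_R^{1/2}\psi\|\,\|L_+\pi\psi\|+cg\la\psi,N_R\psi\ra\\
&\le(4\epsilon^2D+cg)\la\psi,N_R\psi\ra+g^2\|L_+\pi\psi\|^2.
\end{align*}
What is left at order $g^2$ is the centered operator
$\i[L_{\rm c},A_{\rm c}]-\pi L_-L_+\pi\in\cB_{\widehat S}$. Its compression to $\cH_S$ is
$2Y+\i[L_0,A_S]-Y=Y^\natural$. As $\cH_{\widehat S}$ is finite dimensional, this operator is at
least $c_1N_S-cN_0$ for some $c_1>0$. For small $g$ we obtain
\beq
\i[L,A]\ge N_g:=\tfrac D6N_R+c_1g^2N_S.
\label{eq-strict}
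\eeq
A multiple of $A$ therefore satisfies (HYP)(1) with $F=0$, and the system is hyperbolic.

\medskip\noindent{\sl Step 3: a virial inequality.} For a local vector $\varphi\perp\Omega$ set
\[
{\rm var}(\varphi)=\lim_{t\to\infty}\frac1t\Big\|\int_0^t\e^{\i sL}\varphi\,\d s\Big\|^2
=2\Re\int_0^\infty\la\varphi,\e^{\i tL}\varphi\ra\d t.
\]
This is unchanged if $\i LB$ is added to $\varphi$, for local $B$. Also
$\zeta\cdot\kappa^0\zeta={\rm var}(\zeta\cdot\cJ)\ge0$. Suppose that this number vanishes; we must
show that $\zeta\in\rr\bone$. With $V^\zeta=\sum_j\zeta_jV_j$ we have
$\zeta\cdot\cJ=\i g^2L_{\rm c}V^\zeta-\i gLV^\zeta$. So for every traceless $B\in\cO_S$,
\[
\varphi^B:=\i g^2L_{\rm c}V^\zeta+\i LB=\i gL_{\rm c}(gV^\zeta+B)
\]
has variance zero.

Fix $g$, and let the deformation parameter $\theta$ of Section~\ref{sec-abstract} tend to $0$. For
local $\varphi$ write $\varphi_\theta=\sum_n\theta^nA^n\varphi/n!$. Set
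$v_\theta^B=\int_0^\infty\e^{tZ_0}\varphi^B_\theta\,\d t$. Then
\[
Z_0v_\theta^B=-\varphi_\theta^B,\qquad v_\theta^B=v_\theta^0-B_\theta.
\]
By~\eqref{eq-zero}, vanishing of the variance means $\Re\la\varphi^B_{-\theta},v_\theta^B\ra=0$.
By~\eqref{eq-diss0} and~\eqref{eq-strict}, $-\Re Z_0\ge\theta(1-O(\theta))N_g$ on $\cE$. This
extends to the domain of $Z_0$, because $\cE$ is a core and the form of $N_g$ is closed. Hence
\begin{align*}
\theta(1-O(\theta))\|N_g^{1/2}v_\theta^B\|^2
&\le\Re\la\varphi_\theta^B-\varphi^B_{-\theta},v_\theta^B\ra\\
&=2\theta\,\Re\la A\varphi^B,v_\theta^B\ra+O(\theta^2)\|v_\theta^B\|.
\end{align*}
Since $v_\theta^B\perp\Omega$, these vectors stay bounded in the form norm of $N$. Let $v$ be a weak
limit of $v_\theta^0$ along a sequence $\theta\to0$. For every traceless $B\in\cO_S$ and every
local $\psi$ we get
\beq
\|N_g^{1/2}(v-B)\|^2\le2\Re\la A\varphi^B,v-B\ra,\qquad
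\la-\i L\psi,v-B\ra=-\la\psi,\varphi^B\ra.
\label{eq-virial}
\eeq

\noindent{\sl Step 4: conduction.} Choose $B$ to be the orthogonal projection of $v$ onto $\cH_S$.
Put $u=v-B$ and $\varphi=\varphi^B$, so that $\|u\|\le\|N_R^{1/2}u\|$. The vector $\varphi$ lies in
$\cH_{\widehat S}$, and no site of $\widehat S$ is a child. Thus all $C_x^\ast$ and $E_x$ annihilate
$\varphi$, and
\[
A\varphi=-\i L\varphi+\i L'\varphi+g(A_{\rm c}+\i L_{\rm c})\varphi.
\]
At most two roots are occupied in $\varphi$, so (RES)(2) gives
$|\la L'\varphi,u\ra|\le3\epsilon\sqrt D\|\varphi\|\|N_R^{1/2}u\|$. Use the second relation
in~\eqref{eq-virial} with $\psi=\varphi$, and insert the result in the first:
\[
\tfrac D6\|N_R^{1/2}u\|^2+2\|\varphi\|^2\le(6\epsilon\sqrt D+cg)\|\varphi\|\,\|N_R^{1/2}u\|.
\]
For small $g$, independently of $\zeta$, this forces $\varphi=0$. That is,
$[H_S+V,V^\zeta+B/g]=0$, and (IRR)(2) gives $\zeta\in\rr\bone$.\qed

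\begin{lemma}\label{lem-line}
Consider a line of couplings $\Phi^{(0)}+g\Phi^{(1)}$, $g\in\rr$, all of whose terms are supported in
one finite set $X_0$. If the OQ2S is conducting for one value of $g$, then it is conducting for
all $g$ outside a locally finite set.
\end{lemma}

\proof Fix a bounded open interval $U$ containing the given value. In Lemma~\ref{lem-mourre} take
\[
w_x=\min\big(1,w_0\e^{\epsilon\,{\rm dist}(x,X_0)}\big),\qquad w_0>0,
\]
where the distance refers to adjacency in $R$. By local finiteness, $\Lambda=S\cup\{x:w_x<1\}$ is a
finite set. The commutator of $A_w$ with the Liouvillean of the coupling is centered and has norm
$O(w_0)$. We choose $w_0$ so that this norm is at most $1$ for $g\in U$.

Let $\Pi$ be the projection onto $\cH_\Lambda\ominus\cc\Omega$. Then
\[
1-|\Omega\ra\la\Omega|\le\Pi+N_{G\setminus\Lambda},\qquad
N\le|\Lambda|\Pi+(|\Lambda|+1)N_{G\setminus\Lambda}.
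\]
Since $D\ge10$, we get $\i[L,A_w]\ge N_{G\setminus\Lambda}-\Pi$. Thus (HYP)(1) holds for all $g\in U$,
with the same $A=(|\Lambda|+1)A_w$ and $F=(2|\Lambda|+1)\Pi$.

We may also fix $\theta$. A change of $g$ is a perturbation of type $W$ in Lemma~\ref{lem-semi}, so
$\sT(g)$ extends to an entire function. Lemma~\ref{lem-gap} applies at every $g\in U$. It shows
that hyperbolicity fails exactly on the relatively closed set $U_0$ where $\sT(g)$ has an
eigenvalue of modulus one.

Suppose that $U_0$ accumulates at $g_0\in U$, say from the right. Near $g_0$, the eigenvalues of
$\sT(g)$ close to the unit circle are all the branches of finitely many Puiseux
series~\cite[Sections~II.1 and~VII.1]{Kato}. We write them as
\[
\e^{\i\phi},\qquad\phi=\sum_{k\ge0}a_k(g-g_0)^{k/p}.
\]
One such $\phi$ is real along a sequence $g\downarrow g_0$, with the positive root. So all its
coefficients are real. Suppose $a_k\ne0$ for some $k$ not divisible by $p$, and take the least such
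$k$. At the real point $g=g_0-h^p$, the two branches $(g-g_0)^{1/p}=\e^{\pm\i\pi/p}h$ have
\[
\Im\phi=\pm a_k\sin(\pi k/p)h^k+O(h^{k+1}).
\]
For small $h>0$ one of them gives an eigenvalue outside the unit disc, contradicting
Lemma~\ref{lem-gap}. Hence $\phi$ is a real power series in $g-g_0$, and $U_0$ contains a
neighborhood of $g_0$.

The accumulation points of $U_0$ thus form an open and closed subset of $U$. It is not all of $U$,
so it is empty.

Finally, $1-\sT(g)$ is Fredholm on a connected complex neighborhood of $U$ and is invertible at one
point. By the analytic Fredholm theorem~\cite[Section~XI.8]{GGK}, its inverse is meromorphic
there. By~\eqref{eq-kappa}, the determinant of $\kappa^0(g)$ on $\bone^\perp$ agrees on
$U\setminus U_0$ with a meromorphic function that is not identically zero. Its zeros do not
accumulate in $U$. Since $\kappa^0\ge0$ and $U$ can be taken arbitrarily large, the lemma
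follows.\qed

\noindent{\bf Proof of Theorem~\ref{thm-models}.} Part~(1) was proved above. Part~(2) follows from
Lemmata~\ref{lem-weak} and~\ref{lem-line}.

In Part~(3), openness is Proposition~\ref{prop-open}. For density, take $H_S$ real and diagonal with
simple spectrum, $Q_j^1$ the matrix with all entries $1$, and $Q_j^2=Q_j^3=0$. Then (IRR) holds, so
there is a real, finitely supported coupling for which the system is conducting. Join it by a
line to any finitely supported coupling and apply Lemma~\ref{lem-line}. Since $S$ is finite, the
finitely supported couplings are dense, and the result follows.\qed

\subsection{Remarks}

{\bf 1. On the thermodynamic limit.} The theorem of~\cite{TDL} on OQ2S assumes high temperature and
(SE). By Theorem~\ref{thm-main}(1), its ergodicity hypothesis holds at sufficiently high
temperature on a non-empty open set of interactions. For these systems the measures $Q_{\nu,t}$
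justified there at fixed time have the large deviations of Theorem~\ref{thm-main}(4).

\medskip\noindent{\bf 2. On the PREF.} As explained in~\cite{EF2}, the steady state theorem for
$\fF^{\rm 2tm}$ follows from the transient one, while for $\fF^{\rm anc}$ and $\fF^{\rm qpsc}$ it
requires an exchange of two large time limits. Here that exchange is justified
by~\eqref{eq-master}, in which both times are carried by semigroups with a spectral gap on the
same Hilbert space. No asymptotic abelianness is used.

\medskip\noindent{\bf 3. On the temperature.} The radius $\rho$ depends on the system. It is limited
by the size of the gap, by Lemma~\ref{lem-dress}, and by the domain of analyticity of $V_\xi$. For
the same reasons the large deviation principle is local. We have no result at low temperature.

\medskip\noindent{\bf 4. On the geometry.} Step~3 of Lemma~\ref{lem-mourre} uses that each site has
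many children and at most one parent. Assumption~(HYP) should not be expected for translation
invariant short range reservoirs on $\zz^d$. There the normalized energy of a large cube is an
almost conserved vector on which $N$ stays bounded. The fluctuation theorems for such reservoirs
remain open. We also do not know whether hyperbolic interactions are dense among all reservoir
interactions on a set without geometric structure. The density in Theorem~\ref{thm-models}(3)
concerns only the coupling.

\end{document}
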